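# A super-logarithmic lower bound for universal TSP and universal Steiner trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-point metric spaces on which every universal tour and every universal Steiner tree has approximation ratio $\Omega(\log^{3/2}n/(\log\log n)^{7/2})$. The best previous lower bound for both problems was $\Omega(\log n)$, and the best upper bound is $O(\log^2 n)$. The hard space is a high-dimensional grid with the $\ell_\infty$ metric. We also show that the exponent $3/2$ is exact for this grid.

## 1. Introduction

Let $(V,c)$ be a finite metric space with a root $r$. For $X\subseteq V$, let $\mathrm{opt}_{\rm TSP}(X)$ and $\mathrm{opt}_{\rm ST}(X)$ be the costs of an optimal tour and an optimal Steiner tree for $X\cup\{r\}$.

A *universal tour* is a linear order on $V$, given by a bijection $\pi:V\to\{1,\dots,|V|\}$. Its cost $c_\pi(X)$ is the length of the tour that starts at $r$, visits $X$ in this order, and returns to $r$. A *universal Steiner tree* is a spanning tree $T$ on $V$. Its cost on $X$ is the length $c(T[X])$ of its minimal subtree containing $X\cup\{r\}$. Following Jia et al. [12], define

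$$
\rho_{\rm TSP}(V)=\min_\pi\max_X\frac{c_\pi(X)}{\mathrm{opt}_{\rm TSP}(X)},\qquad
\rho_{\rm ST}(V)=\min_T\max_X\frac{c(T[X])}{\mathrm{opt}_{\rm ST}(X)},
$$

where $X\not\subseteq\{r\}$. The depth-first order $\pi$ of a tree $T$ satisfies $c_\pi(X)\le 2c(T[X])$. Hence

$$
\rho_{\rm TSP}(V)\le 2\rho_{\rm ST}(V). \tag{1}
$$

### Previous results

For general $n$-point metrics, the best bounds known to us are the following.

* **Steiner tree lower bound.** Jia et al. [12] derived $\Omega(\log n)$ from the online lower bound of Imase and Waxman [11]. Busch et al. [2] list this as the best known lower bound, even when the tree must be a subgraph of a given graph.
* **TSP lower bound.** Bhalgat, Chakrabarty and Khanna [1] and, independently, Gorodezky, Kleinberg, Shmoys and Spencer [7] proved $\Omega(\log n)$ using random walks on expanders. This improved on Hajiaghayi, Kleinberg and Leighton [10]. The bounds of [1] cover both problems, use $\Theta(\log n)$ terminals, and also apply to randomized and differentially private algorithms.
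* **Upper bound.** Gupta, Hajiaghayi and Räcke [9] proved $O(\log^2 n)$ for both problems.

Erschler and Mitrofanov [5] obtained TSP lower bounds for spheres and cubes by a topological argument. Those bounds are linear in the dimension and do not exceed $O(\log n)$.

There is a barrier at $\log n$. A *random* tree or tour achieves expected ratio $O(\log n)$ on every fixed terminal set [6, 12, 15]. So no distribution of terminal sets chosen independently of the solution can prove more.

### New results

**Theorem 1.** For every sufficiently large $n$ there is an $n$-point metric space $V$ such that, for every choice of root,

$$
\rho_{\rm TSP}(V),\ \rho_{\rm ST}(V)\ =\ \Omega\!\left(\frac{\log^{3/2}n}{(\log\log n)^{7/2}}\right).
$$

Thus $O(\log n)$-approximate universal tours and trees do not always exist, and randomization improves the worst-case ratio by a factor of at least $\log^{1/2-o(1)}n$.

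The hard space is the grid

$$
V_d=\{0,\,1/d^2,\,2/d^2,\,\dots,\,1\}^d\ \subset\ Q=[0,1]^d
$$

with the $\ell_\infty$ metric.

**Theorem 2.** For all sufficiently large $d$, every order $\pi$ on $V_d$ and every root $r\in Q$, there is a set $X\subseteq V_d$ with

$$
|X|=O(d^{3/2}/\log^2 d),\qquad \mathrm{opt}_{\rm TSP}(X)\le 16,\qquad c_\pi(X)=\Omega(d^{3/2}/\log^2 d).
$$

To deduce Theorem 1, take the largest $d$ with $(d^2+1)^d\le n$, so that $d=\Theta(\log n/\log\log n)$. Add arbitrary points of $Q$ to $V_d$ until there are $n$ points. Apply Theorem 2 to the restriction of any order to $V_d$, and use (1).

Theorem 2 is tight up to powers of $\log d$.

**Theorem 3.** For every root, $\rho_{\rm ST}(V_d)=O(d^{3/2}\log^{7/2}d)$. Consequently, with $n=|V_d|$, both $\rho_{\rm TSP}(V_d)$ and $\rho_{\rm ST}(V_d)$ equal $(\log n)^{3/2\pm o(1)}$.

Our lower bound concerns a single tour or tree, as in the original definition [12]. For the expected cost of randomized or private algorithms, the growth rate $\log n$ in [1] is already optimal. We make no claim about the variant in which each vertex chooses its own path to the root.

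## 2. Plan of the lower bound

We write $\|x\|$ for the $\ell_\infty$ norm and $|x|$ for the Euclidean norm. The Euclidean unit ball in $\mathbb R^d$ is $\mathbb B$. For a $d\times d$ matrix $M$, the nuclear norm $\|M\|_*$ is the sum of its singular values. Equivalently,

$$
\|M\|_*=\max\{\operatorname{tr}(MO^{\mathsf T}): O\text{ orthogonal}\}.
$$

Throughout, $d$ is sufficiently large, and

$$
\varepsilon=\frac1{400},\quad
k=\Big\lfloor\frac{d}{13\ln d}\Big\rfloor,\quad
\sigma=12800\sqrt{\frac{\ln d}{d}},\quad
\beta=3\sqrt{\ln d},\quad
R=\beta\sigma,\quad
g=\lfloor 1/R\rfloor .
$$

Thus $g=\Theta(\sqrt d/\log d)$ and $kg=\Theta(d^{3/2}/\log^2d)$. We do not optimize constants. A standard Gaussian vector $G\in\mathbb R^d$ satisfies

$$
\Pr[\|G\|>\beta]\le 2d\,e^{-\beta^2/2}=2d^{-7/2}. \tag{2}
$$

**Definition.** A *compression* is a Lipschitz map $F:\mathbb R^d\to\mathbb R^d$ with $\|DF\|_*\le\varepsilon d$ almost everywhere. A set $Z\subseteq Q$ is *compressible* if some compression satisfies $\|F(z)-z\|\le 1/10$ for all $z\in Z$.

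The first lemma does not involve orders. It is in the spirit of Gromov's waist theorems [8], with a different notion of a large fibre.

**Lemma 4.** If $1\le m\le d/(6\ln d)$, then every continuous map $f:Q\to\mathbb R^m$ has a nonempty fibre $f^{-1}(y)$ that is not compressible.

Now fix an order $\pi$ on $V_d$. For $x\in Q$, let

$$
N(x)=\{v\in V_d:\|v-x\|<d^{-2}\}.
$$

Call $Z\subseteq Q$ *layered* if there are disjoint intervals $I_1,\dots,I_k\subset\mathbb R$ such that $\pi(N(z))$ meets every $I_i$, for every $z\in Z$. The intervals must be the same for all $z$.

**Lemma 5.** There is a continuous map $f:Q\to\mathbb R^{2k+2}$ each of whose nonempty fibres is compressible or layered.

**Lemma 6.** Let $Z\subseteq Q$ be nonempty, compact and layered. Then either $Z$ is compressible, or there is $X\subseteq V_d$ with

$$
|X|\le 2kg,\qquad \mathrm{opt}_{\rm TSP}(X)\le16,\qquad c_\pi(X)\ge kg/80. \tag{3}
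$$

**Proof of Theorem 2.** Since $2k+2\le d/(6\ln d)$, Lemma 4 applies to the map of Lemma 5. It gives a nonempty compact fibre that is not compressible, and is therefore layered. Lemma 6 gives the required set. ∎

The factor $k$ comes from topology and the factor $g$ from Gaussian sampling. As in [1], the terminal set is the union of two independent samples that are far apart in the metric but interleaved in the order. Here they interleave about $g$ times per interval, on average over the $k$ intervals.

## 3. Proof of Lemma 4

Suppose that every fibre is compressible. We patch the compressions together, find a continuously varying point outside their images, and contradict Brouwer's fixed point theorem.

### Step 1. Smooth compressions have small images

Call a compression *smooth* if it is $C^1$ and

$$
\|DF(x)-DF(x')\|_{\rm op}\le d^3|x-x'|\qquad\text{for all }x,x'.
$$

Convex combinations of smooth compressions are smooth compressions.

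Any compression $F$ is $\varepsilon d$-Lipschitz in the Euclidean norm. Put $\widetilde F(x)=\mathbb E\,F(x+d^{-2}G)$. Then $|\widetilde F-F|\le d^{-1/2}$, and $D\widetilde F(x)=\mathbb E\,DF(x+d^{-2}G)$ has nuclear norm at most $\varepsilon d$. The derivative of $D\widetilde F$ in a unit direction $u$ is

$$
d^2\,\mathbb E\big[\langle G,u\rangle\, DF(x+d^{-2}G)\big],
$$

which has operator norm at most $d^3$. So $\widetilde F$ is a smooth compression. It follows that each $y\in f(Q)$ has a smooth compression $F^y$ with

$$
\|F^y(x)-x\|<1/5\qquad\text{for }x\in f^{-1}(y). \tag{4}
$$

We claim that every smooth compression $F$ satisfies

$$
\operatorname{vol}\big(F(Q)+d^{-6}\mathbb B\big)\le(10\varepsilon)^d. \tag{5}
$$

Divide $Q$ into cubes of side $h=d^{-5}$. Such a cube $C$ lies within Euclidean distance $\tau=h\sqrt d/2$ of its centre $x_0$. Put $A=DF(x_0)$. Since $d^3\tau^2/2+d^{-6}\le\varepsilon\tau$, Taylor's theorem gives

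$$
F(C)+d^{-6}\mathbb B\ \subseteq\ F(x_0)+\tau(A\mathbb B+\varepsilon\mathbb B).
$$

Let $s_1,\dots,s_d$ be the singular values of $A$. Both $A\mathbb B$ and $\varepsilon\mathbb B$ lie in a common centred ellipsoid with semiaxes $s_i+\varepsilon$. By the AM–GM inequality, $\prod_i(s_i+\varepsilon)\le(2\varepsilon)^d$. Also $\operatorname{vol}(\mathbb B)\le(5/\sqrt d)^d$. So the set on the right has volume at most

$$
(2\tau)^d(5/\sqrt d)^d(2\varepsilon)^d=(10\varepsilon h)^d.
$$

Summing over the $h^{-d}$ cubes proves (5).

### Step 2. Patching

For $y\in f(Q)$, the set

$$
U_y=\mathbb R^m\setminus f\big(\{x\in Q:\|F^y(x)-x\|\ge1/5\}\big)
$$

is open, and it contains $y$ by (4). By compactness there is $\delta>0$ such that every closed $\ell_\infty$ ball of radius $2\delta$ centred in $f(Q)$ lies in some $U_y$.

Tile $\mathbb R^m$ by cubes of side $\delta$, and take the standard triangulation with $m!$ simplices per cube. Let $\mathcal K$ be the finite set of closed $m$-simplices that meet $f(Q)$. For each vertex $v$ of these simplices, the union of all simplices containing $v$ lies in some $U_y$. Choose such a $y$ and set $F_v=F^y$. By (4) and the Lipschitz bound, $|F_v(x)|\le d^2$ for all $x\in Q$.

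For $y\in\bigcup\mathcal K$, let $\lambda_v(y)$ be its barycentric coordinates, and put

$$
H(x,y)=\sum_v\lambda_v(y)F_v(x).
$$

The map $H$ is continuous, each $H(\cdot,y)$ is a smooth compression, and

$$
\|H(x,f(x))-x\|\le1/5\qquad\text{for all }x\in Q. \tag{6}
$$

### Step 3. A continuously varying omitted point

For each vertex $v$, choose $\xi_v$ independently and uniformly in $[0,d]^d$. Let $\zeta(t)=1/4+\operatorname{dist}(t,\mathbb Z)$. Applying $\zeta$ coordinatewise, define the continuous map

$$
p(y)=\zeta\Big(\sum_v\lambda_v(y)\xi_v\Big)\in[1/4,3/4]^d .
$$

For fixed $y$, the vector $p(y)$ has density at most $4^d$. To see this, choose $v$ with $\lambda_v(y)\ge1/(m+1)\ge1/d$ and condition on the other $\xi$'s. The coordinates of the sum are then independent and uniform on intervals of length at least $1$. Each has density at most $2$ modulo $1$, and so density at most $4$ after applying $\zeta$. By (5),

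$$
\Pr\big[p(y)\in H(Q,y)+d^{-6}\mathbb B\big]\le(40\varepsilon)^d=10^{-d}. \tag{7}
$$

For $\Delta\in\mathcal K$, let $E_\Delta$ be the event that $H(x,y)=p(y)$ for some $x\in Q$ and $y\in\Delta$. Consider the points of $\Delta$ whose barycentric coordinates are multiples of $d^{-10}$. There are at most $d^{11m}$ of them. Every $y\in\Delta$ has such a point $y'$ with

$$
\sum_v|\lambda_v(y)-\lambda_v(y')|\le2md^{-10}\le2d^{-9}.
$$

If $H(x,y)=p(y)$, then, because $\zeta$ is $1$-Lipschitz,

$$
|H(x,y')-p(y')|\le2d^{-9}(d^2+d^{3/2})\le d^{-6}.
$$

So (7) gives $\Pr[E_\Delta]\le d^{11m}10^{-d}$.

The event $E_\Delta$ depends only on the variables $\xi_v$ at the vertices of $\Delta$. At most $3^m m!\le d^m$ simplices share a vertex with $\Delta$, counting $\Delta$ itself. The Lovász local lemma [4] says that finitely many events of probability at most $q$, each mutually independent of all but at most $D$ others, can all be avoided if $eq(D+1)\le1$. Here

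$$
eq(D+1)\le e\,d^{12m}10^{-d}\le e\,(e^2/10)^d<1.
$$

We can therefore fix the $\xi_v$ so that $H(x,y)\ne p(y)$ for all $x\in Q$ and $y\in\bigcup\mathcal K$.

### Step 4. The contradiction

By (6), the continuous map

$$
x\longmapsto x-H(x,f(x))+p(f(x))
$$

sends $Q$ into $[1/20,19/20]^d\subset Q$. By Brouwer's theorem it has a fixed point. At that point $H(x,f(x))=p(f(x))$, contradicting Step 3. ∎

## 4. Proof of Lemma 5

We use the classical separation property of zeros of orthogonal polynomials [16, Chapter III], and include its short proof.

For $v\in V_d$ and $x\in Q$, let

$$
w_v(x)=\prod_{j=1}^d\max\{0,\,1-d^2|x_j-v_j|\}.
$$

These weights are continuous, sum to $1$, and are positive exactly for $v\in N(x)$. Let $\nu_x$ be the probability measure on $\mathbb R$ with mass $w_v(x)$ at $\pi(v)$. Define

$$
f(x)=\Big(\int t^a\,d\nu_x(t)\Big)_{a=1}^{2k+2}.
$$

Let $Z$ be a nonempty fibre. For polynomials $P$ of degree at most $2k+2$, the value $\Lambda(P)=\int P\,d\nu_z$ is the same for all $z\in Z$.

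**Case 1: some $z\in Z$ has $|N(z)|\le k+1$.** Put $P(t)=\prod_{v\in N(z)}(t-\pi(v))$. Then $\Lambda(P^2)=0$, so $\varnothing\ne N(z')\subseteq N(z)$ for every $z'\in Z$. Hence $\|z'-z\|\le2d^{-2}$. The constant map with value $z$ shows that $Z$ is compressible.

**Case 2: every $\nu_z$ with $z\in Z$ has at least $k+2$ atoms.** Then $(P,S)\mapsto\Lambda(PS)$ is an inner product on polynomials of degree at most $k+1$. Let $P$ be the monic polynomial of degree $k+1$ that is orthogonal to all polynomials of lower degree. Every $\nu_z$ has an atom at which $P\ne0$.

Suppose $P$ changes sign at no more than $k$ points, and let $S$ be the monic polynomial with simple zeros at exactly those points. Then $PS\ge0$ on $\mathbb R$, and $PS$ vanishes only at zeros of $P$. So $\Lambda(PS)>0$, contradicting orthogonality. Hence $P$ has distinct real zeros $\theta_0<\dots<\theta_k$.

For $1\le i\le k$, put

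$$
I_i=(\theta_{i-1},\theta_i),\qquad S_i(t)=\frac{P(t)}{(t-\theta_{i-1})(t-\theta_i)} .
$$

The polynomial $PS_i$ is nonnegative outside $I_i$ and vanishes only at zeros of $P$. By orthogonality, its integral against every $\nu_z$ is zero. So every $\nu_z$ has an atom in $I_i$, and $Z$ is layered. ∎

## 5. Proof of Lemma 6

Let $I_1,\dots,I_k$ be the intervals for $Z$. Assume that no set satisfies (3). We construct a compression for $Z$.

### An interleaving kernel

A *packet* is a tuple $(v_1,\dots,v_k)$ of grid points with $\pi(v_i)\in I_i$ and pairwise distances at most $2d^{-2}$. Since $Z$ is layered, $N(z)$ contains a packet for every $z\in Z$.

For $u\in\mathbb R^d$, let $(v_1(u),\dots,v_k(u))$ be a packet minimizing $\|v_1-u\|$. Break ties by a fixed order on the finitely many packets, so that the choice is Borel measurable. If $z\in Z$ and $\|u-z\|\le R$, then $\|v_1(u)-u\|\le R+d^{-2}$. Hence

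$$
\|v_i(u)-z\|\le2R+3d^{-2}\le3R\qquad\text{for all }i. \tag{8}
$$

A *sample at* $x\in\mathbb R^d$ is generated from independent standard Gaussian vectors $G_1,\dots,G_g$ and independent uniform variables $U_1,\dots,U_g\in(0,1)$. It consists of the $g$ packets chosen at the points $x+\sigma G_a$. Its *marks in layer $i$* are the real numbers

$$
\pi\big(v_i(x+\sigma G_a)\big)+U_a,\qquad a=1,\dots,g.
$$

The $U_a$ serve only to break ties.

Given $z,x\in\mathbb R^d$, take a red sample at $z$ and an independent blue sample at $x$. Sort their $2g$ marks in layer $i$, and let $A_i$ be the number of adjacent pairs with different colours. Define

$$
K(z,x)=\frac1{kg}\sum_{i=1}^k\mathbb E A_i\ \in[0,2].
$$

This is the integral of a fixed bounded Borel function against a product of Gaussian densities centred at $z$ and $x$. So $K$ is smooth and has bounded first derivatives.

If $x=z$, the $2g$ marks in a layer are independent, identically distributed and atomless. Their sorted colours form a uniformly random arrangement of $g$ reds and $g$ blues. Each of the $2g-1$ adjacent pairs differs with probability $g/(2g-1)$. Therefore

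$$
K(z,z)=1. \tag{9}
$$

**Claim A.** If $z,x\in Z$ and $\|z-x\|\ge1/10$, then $K(z,x)<1/2$.

*Proof.* Suppose that $K(z,x)\ge1/2$. Let $\mathcal E$ be the event that all $2g$ Gaussian vectors have $\ell_\infty$ norm at most $\beta$. By (2), $\Pr[\mathcal E^c]\le4gd^{-7/2}\le1/8$. Since $\sum_iA_i\le2kg$,

$$
\mathbb E\Big[\mathbf 1_{\mathcal E}\sum_iA_i\Big]\ge\frac{kg}2-\frac{kg}4=\frac{kg}4 .
$$

Fix an outcome in $\mathcal E$ with distinct marks and $\sum_iA_i\ge kg/4$. Let $X$ be the set of all grid points in the two samples, so $|X|\le2kg$.

By (8), red points are within $3R$ of $z$, and blue points are within $3R$ of $x$. So points of different colours are at distance at least $1/10-6R\ge1/20$. In particular, no point has both colours.

The points of $X$ with rank in $I_i$ are exactly the $i$th entries of the sampled packets. They form a contiguous block in the order on $X$, and $A_i$ is the number of colour changes in that block. The blocks are disjoint, so

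$$
c_\pi(X)\ge\frac1{20}\sum_iA_i\ge\frac{kg}{80}.
$$

On the other hand, a tour can visit the red packets one after another, and then the blue packets. Moves within packets cost at most $2gk\cdot2d^{-2}\le1$ in total. Moves between packets of the same colour cost at most $2g\cdot6R\le12$. The three remaining moves, including the two at the root, cost at most $3$. So $X$ satisfies (3), contrary to our assumption. ∎

The next claim is the main analytic estimate. It uses the fact that a new mark can be inserted into a sorted list in only a few places.

**Claim B.** Let $x,z^1,\dots,z^d\in\mathbb R^d$ and $b_1,\dots,b_d\in[-1,1]$. Let $M$ be the matrix whose $j$th row is $b_j\nabla_xK(z^j,x)$. Then $\|M\|_*\le d/3200$.

*Proof.* Take one blue sample at $x$, generated by $(G_a,U_a)_{a\le g}$, and independent red samples at $z^1,\dots,z^d$. Let $A_{ij}$ be the number of colour changes in layer $i$ between the blue sample and the $j$th red sample. Differentiating the Gaussian densities, and then using the symmetry of the $g$ blue packets, gives

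$$
\nabla_xK(z^j,x)=\frac1{kg\sigma}\sum_{i=1}^k\sum_{a=1}^g\mathbb E[A_{ij}G_a]
=\frac1{k\sigma}\sum_{i=1}^k\mathbb E[A_{ij}G_1].
$$

Let $A^-_{ij}$ be the same count after deleting the blue mark generated by $(G_1,U_1)$. It is independent of $G_1$, so $\mathbb E[A^-_{ij}G_1]=0$. Also $A_{ij}-A^-_{ij}\in\{0,1,2\}$. Hence

$$
M=\frac1{k\sigma}\sum_{i=1}^k\mathbb E\big[Y_iG_1^{\mathsf T}\big],\qquad
Y_i=\big(b_j(A_{ij}-A^-_{ij})\big)_{j=1}^d,\qquad |Y_i|\le2\sqrt d .
$$

Fix $i$ and condition on all the randomness except $(G_1,U_1)$. This fixes the other $dg+g-1$ marks of layer $i$, over all the samples together. The vector $Y_i$ depends only on the gap between these marks into which the remaining mark falls. So, almost surely, $Y_i$ lies in a set $\mathcal Y$ determined by the conditioning, consisting of at most $dg+g\le d^2$ vectors of length at most $2\sqrt d$.

The expected maximum of $N$ centred Gaussian variables of variance at most $s^2$ is at most $s\sqrt{2\ln N}$. So for any fixed orthogonal matrix $O$, still conditionally,

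$$
\mathbb E\langle Y_i,OG_1\rangle\le\mathbb E\max_{y\in\mathcal Y}\langle y,OG_1\rangle
\le2\sqrt d\,\sqrt{2\ln(d^2)}=4\sqrt{d\ln d}.
$$

Remove the conditioning and average over $i$. This gives

$$
\operatorname{tr}(MO^{\mathsf T})\le\frac{4\sqrt{d\ln d}}{\sigma}=\frac d{3200}.
$$

Maximizing over $O$ proves the claim. ∎

### The compression

We recover position from the kernel by a formula modelled on McShane's Lipschitz extension. Define $F=(F_1,\dots,F_d):\mathbb R^d\to\mathbb R^d$ by

$$
F_j(x)=\min_{z\in Z}\Big\{z_j+4\big(1-K(z,x)\big)^2\Big\}.
$$

The minimum is attained because $Z$ is compact. The functions in braces are Lipschitz in $x$, uniformly in $z$. So $F$ is Lipschitz, and hence differentiable almost everywhere.

Let $x$ be a point of differentiability, and let $z^j$ attain the minimum for $F_j(x)$. The smooth function in braces with $z=z^j$ is at least $F_j$ everywhere and equals it at $x$. Their gradients therefore agree at $x$:

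$$
\nabla F_j(x)=8\big(K(z^j,x)-1\big)\nabla_xK(z^j,x).
$$

Claim B with $b_j=K(z^j,x)-1$ gives $\|DF(x)\|_*\le8d/3200=\varepsilon d$. So $F$ is a compression.

Finally, let $x\in Z$. Taking $z=x$ and using (9) gives $F_j(x)\le x_j$. For the lower bound, consider any $z\in Z$.

* If $\|z-x\|<1/10$, the expression in braces is at least $z_j\ge x_j-1/10$.
* If $\|z-x\|\ge1/10$, Claim A shows that it is at least $1\ge x_j$.

Thus $\|F(x)-x\|\le1/10$ on $Z$, and $Z$ is compressible. ∎

This completes the proofs of Theorems 1 and 2.

## 6. Proof of Theorem 3

We follow the scheme of Gupta, Hajiaghayi and Räcke [9]: draw $O(\log n)$ random hierarchies of partitions, and assign each point to a hierarchy in which it is well inside its clusters. We use partitions with separation rate about $\sqrt d$, as in Charikar et al. [3] for $\ell_2$ and Naor [14] for $\ell_\infty$. We need a tail bound for them, which we get from the Poisson sampling rule used by Li and El Gamal [13].

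For $a\in\mathbb R^d$, let $e_a$ be the unit vector indexed by $a$ in the sequence space $\ell_1(\mathbb R^d)$.

**Lemma 7.** Let $s>0$ and $0<\eta\le1$. There are jointly distributed centres $a(x)\in\mathbb R^d$ and weights $h(x)\in[0,1]$, for $x\in V_d$, with the following properties.

1. $a(x)\sim\mathcal N(x,s^2I)$ and $\Pr[h(x)<1]\le\eta$.
2. The pseudometric $D(x,y)=\|h(x)e_{a(x)}-h(y)e_{a(y)}\|_1$ satisfies, for $x\ne y$,
$$
\mathbb E\exp\Big(\frac{\eta s\,D(x,y)}{4|x-y|}\Big)\le e^4 .
$$

*Proof.* Let $\gamma$ be the density of $\mathcal N(0,s^2I)$. Take a Poisson process with Lebesgue intensity on $\mathbb R^d\times(0,\infty)$. The *score* of a point $(a,t)$ at $x$ is $S_x(a,t)=t/\gamma(a-x)$.

By a change of variables, the pairs $(a,S_x)$ form a Poisson process of intensity $\gamma(a-x)\,da\,dS$. So the ordered scores $S_x^{(1)}<S_x^{(2)}<\cdots$ form a unit-rate Poisson process, and the corresponding vectors $a$ are independent with law $\mathcal N(x,s^2I)$. Let $a(x)$ be the vector with the least score, and set

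$$
h(x)=\min\big\{1,\ \eta^{-1}\ln(S_x^{(2)}/S_x^{(1)})\big\}.
$$

The ratio $S_x^{(1)}/S_x^{(2)}$ is uniform on $(0,1)$. So $\Pr[h(x)<1]=1-e^{-\eta}\le\eta$, which proves part 1.

Put $\kappa=|x-y|/s$. If $\kappa\ge1$, part 2 follows from $D\le2$, so assume $\kappa<1$. Let $\mathcal P$ be the set of at most four Poisson points that have one of the two least scores at $x$ or at $y$. Let

$$
W=\max_{p\in\mathcal P}|\ln S_x(p)-\ln S_y(p)|.
$$

For $u\in\{x,y\}$, the coordinate of $h(u)e_{a(u)}$ corresponding to $p\in\mathcal P$ equals

$$
\eta^{-1}\Big(\min_{q\in\mathcal P\setminus\{p\}}\ln S_u(q)-\ln S_u(p)\Big),
$$

truncated to $[0,1]$. It changes by at most $2W/\eta$ between $u=x$ and $u=y$. At most two coordinates change, so $D(x,y)\le4W/\eta$.

A point with the least or second least score at $x$ has $a=x+sG$ with $G$ standard Gaussian. For this point,

$$
\ln S_y-\ln S_x=\langle G,x-y\rangle/s+\kappa^2/2 .
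$$

The same holds with $x$ and $y$ exchanged. With $\Gamma$ a standard normal variable, we conclude that

$$
\mathbb Ee^{W/\kappa}\le4\,\mathbb Ee^{|\Gamma|+1/2}\le8e<e^4 .
$$

This proves part 2. ∎

**Choosing the hierarchies.** Put

$$
n=|V_d|,\qquad J=\lceil3\log_2d\rceil,\qquad B=\lceil3\ln n\rceil,\qquad \eta=\frac1{4J},\qquad s_j=2^{-j}.
$$

For each round $b\le B$ and level $1\le j\le J$, apply Lemma 7 independently at scale $s_j$. This gives $a_{b,j}$, $h_{b,j}$ and $D_{b,j}$.

Call $x$ *good in round $b$* if, for all $j$, we have $h_{b,j}(x)=1$ and $\|a_{b,j}(x)-x\|\le\beta s_j$. By (2), this has probability at least $1-J\eta-2Jd^{-7/2}\ge1/2$.

For fixed $j$ and $x\ne y$, part 2 of Lemma 7, independence of the rounds and Markov's inequality show that

$$
\sum_{b=1}^BD_{b,j}(x,y)\le\frac{20B|x-y|}{\eta s_j}\le\frac{80BJ\sqrt d\,\|x-y\|}{s_j} \tag{10}
$$

except with probability at most $e^{4B}e^{-5B}=e^{-B}$. Since $n2^{-B}+n^2Je^{-B}<1$, we can fix an outcome in which every point is good in some round and (10) holds for all $j,x,y$.

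**Building the tree.** Partition $V_d\setminus\{r\}$ into classes $C_1,\dots,C_B$, assigning each point to a round in which it is good. For $0\le j\le J$, the *level-$j$ clusters* of $C_b$ are the maximal nonempty subsets on which $(a_{b,1},\dots,a_{b,j})$ is constant. These partitions are nested. A level-$j$ cluster has diameter at most $2\beta s_j$; for $j=0$ this holds because $Q$ has diameter $1$. Since $2\beta s_J<d^{-2}$, the level-$J$ clusters are singletons.

Order the points by distance from $r$, breaking ties in a fixed way, and represent each cluster by its first point. Join each level-$0$ representative to $r$. Join the representative of every other cluster to that of its parent cluster, if they differ. A representative also represents each smaller cluster containing it. So every point other than $r$ is joined to exactly one earlier point, and we obtain a spanning tree $T$.

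**Bounding the cost.** Fix $X$ and an optimal tour of $X\cup\{r\}$, of length $L$. The subtree $T[X]$ uses only edges associated with clusters that meet $X$. Both ends of such an edge are within $L/2$ of $r$, so its length is at most $L$. At level $j\ge1$, its length is also at most $4\beta s_j$, the bound on the diameter of the parent cluster.

Let $N_{b,j}$ be the number of level-$j$ clusters of $C_b$ that meet $X$. Two points of $C_b$ in different level-$j$ clusters have $D_{b,i}$-distance $2$ for some $i\le j$. The triangle inequality along the tour therefore gives

$$
2(N_{b,j}-1)_+\le\sum_{i=1}^j\ \sum_{xy\text{ in the tour}}D_{b,i}(x,y).
$$

Sum over $b$, and use (10) and $\sum_{i\le j}1/s_i\le2/s_j$. This yields

$$
\sum_b(N_{b,j}-1)_+\le\frac{80BJ\sqrt d\,L}{s_j}.
$$

For each pair $(b,j)$, bound one edge by $L$ and the others by $4\beta s_j$. Then

$$
c(T[X])\le B(J+1)L+320\,\beta BJ^2\sqrt d\,L=O\big(d^{3/2}\log^{7/2}d\big)\,L .
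$$

Since $L\le2\,\mathrm{opt}_{\rm ST}(X)$, this proves the bound on $\rho_{\rm ST}(V_d)$. The last assertion of Theorem 3 follows from (1), Theorem 2 and $\log n=\Theta(d\log d)$. ∎

For general metrics, the worst-case ratio of both problems now lies between $\log^{3/2-o(1)}n$ and $O(\log^2n)$. By Theorem 3, a lower bound with a larger exponent would need a different family of spaces.
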